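\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\db}{\bar\partial}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Pol}{\mathscr{P}}
\newcommand{\one}{\mathbf{1}}

\title[Hankel matrices and the corona problem]{Hankel matrices, iterated
  logarithms and the corona problem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Using a martingale of Hankel matrices, we measure how far a bounded
  holomorphic function is from taking only a few values on each square of
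  a grid. We show that the total error drops to the square of its
  logarithm when more values are allowed, and that this error controls
  the size of corona solutions.

  As applications, we bound corona solutions in all plane domains. For
  instance, in a domain of connectivity $m$ there are solutions with
  \[
  |g| \leq C \log \log \cdots \log m
  \]
  for large $m$, where the number of logarithms is arbitrary and $C$ does
  not depend on the domain. In an arbitrary plane domain the same holds
  with $m$ replaced by the reciprocal distance to the boundary. We do
  not decide whether the logarithms can be removed altogether.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a domain in the Riemann sphere. A holomorphic map
$f \colon \Omega \to \C^n$ is called \emph{corona data} if
\begin{equation} \label{eq:data}
  0 < \delta \leq |f(z)| \leq 1, \qquad z \in \Omega,
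\end{equation}
and a holomorphic map $g$ with $f \cdot g = \sum f_p g_p = 1$ is called a
\emph{solution}. The corona problem asks for a bounded solution.

Carleson \cite{carleson} found one when $\Omega$ is a disc, and finitely
connected domains were soon treated by Stout \cite{stout}, Alling
\cite{alling} and others. Among infinitely connected domains, there are
positive results of Behrens \cite{behrens}, of Jones and Marshall
\cite{jonesmarshall}, and of Garnett and Jones \cite{garnettjones}, who
allowed any boundary contained in a line. Moore \cite{moore} replaced the
line by a $C^{1+\varepsilon}$ curve, NewDelman \cite{newdelman} treated
homogeneous subsets of Lipschitz graphs, and Handy \cite{handy} treated
square Cantor sets with shrinking gaps. On Riemann surfaces there are
counterexamples, due to Cole (see \cite{gamelinbook}) and to Barrett and
Diller \cite{barrettdiller}.

Gamelin \cite{gamelin} put the problem for general plane domains in
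quantitative form. Let $C_m(n,\delta)$ be the least number such that, in
every plane domain of connectivity at most $m$, all data
\eqref{eq:data} have a solution with $|g| \leq C_m(n,\delta)$. These
numbers are finite, and the corona theorem holds in all plane domains
exactly when they are bounded in $m$. Bounds that depend only on the
topology were also given by Hara and Nakai \cite{haranakai}. In an
arbitrary domain, H\"ormander's method \cite{hormander} gives solutions
that grow like a negative power of the distance to the boundary. I know
of no earlier estimate of even logarithmic order in either setting.

In this paper we show that in both settings the growth is slower than
any iterated logarithm. We start from the duality which underlies the
proofs of Carleson's theorem by H\"ormander and Wolff (see
\cite[Chapter~VIII]{garnett}). Put $\xi(w) = \bar w/|w|^2$. For
$\psi \in C_c^\infty(\Omega \cap \C, \C^n)$, let $V$ be the matrix
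\begin{equation} \label{eq:V}
  V_{pq} = f_p \psi_q - f_q \psi_p .
\end{equation}
Integrals are taken with respect to area unless otherwise stated.

\begin{lemma} \label{lem:duality}
  Let $\lambda$ be positive and continuous on $\Omega \cap \C$. If
  \[
  \Bigl| \int \xi(f) \cdot \db \psi \Bigr| \leq \int \lambda\, |\db V|
  \]
  for all $\psi$, then there is a solution on $\Omega \cap \C$ with
  $|g| \leq \delta^{-1} + 2 \lambda$.
\end{lemma}

\begin{proof}
  By the Hahn--Banach theorem there is a measurable matrix $b$ with
  $|b| \leq \lambda$ and
  $\int \xi(f) \cdot \db \psi = \int \sum b_{pq} \db V_{pq}$ for all
  $\psi$. Put $g_q = \xi_q(f) - \sum_p (b_{pq} - b_{qp}) f_p$. Then
  $f \cdot g = 1$ and $\int g \cdot \db \psi = 0$ for all $\psi$, so $g$
  is holomorphic by Weyl's lemma.
\end{proof}

The difficulty is to verify the hypothesis without knowing anything
about the boundary. We use only one fact about $f$: if $P$ is a
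polynomial, then $\db (P(f) V) = P(f) \db V$. The integrals of
$P(f) \db V$ against a refining partition of unity form a martingale,
and the trace norm of the associated Hankel matrices can increase only
by a bounded total amount. On a square where it increases little, either
some polynomial in $f$ nearly annihilates $V$, or a certain determinant
decreases by a fixed factor. The second alternative cannot go on for
long, and this is where the logarithms come from. The use of convex
functions along martingales goes back to Burkholder \cite{burkholder},
and the use of vanishing moments to localise Cauchy transforms goes back
to Vitushkin \cite{vitushkin}.

Section~\ref{sec:main} contains the estimate just described
(Theorem~\ref{the:errors}), a lemma that connects it with
Lemma~\ref{lem:duality} (Lemma~\ref{lem:main}), and the two applications
(Theorems~\ref{the:finite} and \ref{the:general}). After some further
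definitions, we prove these four results in the same order.

\section{Definitions and main results} \label{sec:main}

\subsection{Local errors}

For $t \in \mathbb{Z}$, let $\X_t = 16^{-t} \mathbb{Z}^2 \subset \C$. We
regard the sets $\X_t$ as disjoint and call their elements \emph{nodes}.
If $x \in \X_t$, we put $t_x = t$ and $r_x = 16^{-t}$. Let $B_x$ be the
square $x + [-r_x,r_x]^2$, and let $c B_x$ be the concentric square
dilated by $c$.

The \emph{parent} of $x$ is the node $y \in \X_{t-1}$ with
$x \in y + [-8r_x, 8r_x)^2$. We write $x^{(i)}$ for the $i$th ancestor
of $x$, with $x^{(0)} = x$. Every node has $256$ children, and
\begin{equation} \label{eq:nested}
  B_x \subset \tfrac35 B_{x^{(i)}}, \qquad i \geq 1.
\end{equation}

Let $\Pol_j$ be the polynomials of degree at most $j$ in one variable
$w$, and let $\|a\|$ be the Euclidean norm of the coefficients of $a$.
For bounded degrees, $\|ab\|$ is comparable to $\|a\| \|b\|$.

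\begin{definition}
  Let $\varphi \in C_c^\infty(\C)$, and let $F$ be holomorphic with
  $|F| \leq 1$ near the support of $\varphi$. The \emph{local error} of
  degree $j$ at the node $x$ is
  \[
  e_j(x) = e_j(x;F,\varphi) = \min_{a \in \Pol_j,\ \|a\| = 1}
  \frac{1}{r_x} \int_{B_x} |a(F)|^2 |\varphi| .
  \]
\end{definition}

Thus $e_j(x)$ decreases with $j$, and it is small if $F$ stays close to
$j$ values on the part of $B_x$ where $\varphi$ lives. The following is
our main estimate.

\begin{theorem} \label{the:errors}
  For every $j \geq 1$ there are $j' > j$ and $C$, depending only on
  $j$, with the following property. For all $F$ and $\varphi$ there are
  numbers $\beta_i(x) \geq 0$ such that
  \begin{equation} \label{eq:recursion}
    e_{j'}(x) \leq C\, 512^{-T} e_j(x^{(T)}) + \sum_{i=1}^T \beta_i(x)
  \end{equation}
  for all nodes $x$ and all $T \geq 1$, and
  \begin{equation} \label{eq:beta}
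    \sum_x \lambda_{x^{(i)}} \beta_i(x) \leq C i \int \lambda\,
    |\db \varphi|
  \end{equation}
  whenever $\lambda$ is a Borel function and the numbers $\lambda_y$
  satisfy $0 \leq \lambda_y \leq \lambda$ on $B_y$.
\end{theorem}

The proof is in Section~\ref{sec:errors}.

\subsection{Local errors and solutions}

The next lemma, proved in Section~\ref{sec:lemma}, shows that local
errors of any fixed degree are all that we need to estimate.

\begin{lemma} \label{lem:main}
  Let $f$ satisfy \eqref{eq:data}, let $V$ be given by \eqref{eq:V}, and
  let $j \geq 1$. There is a constant $C = C(n,\delta,j)$ such that
  \[
  \Bigl| \int \xi(f) \cdot \db \psi \Bigr| \leq C \int |\db V| +
  C \sum_{l,p,q=1}^n \sum_x e_j(x; f_l, V_{pq}).
  \]
\end{lemma}

\subsection{Applications}

Put $L_0(s) = s$ and $L_{k+1}(s) = \log (e + L_k(s))$ for $s \geq 0$.
For $k \geq 1$, the function $L_k$ is concave and at least $1$, and it
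grows like the $k$ times iterated logarithm.

\subsubsection{Finitely connected domains}

Our first application concerns Gamelin's constants.

\begin{theorem} \label{the:finite}
  For all $n$, $\delta$ and $k \geq 1$ there is a constant $C$ such that
  \[
  C_m(n,\delta) \leq C L_k(m), \qquad m \geq 1.
  \]
\end{theorem}

\subsubsection{Arbitrary plane domains}

After a M\"obius transformation, the complement $K$ of a plane domain is
a non-empty subset of the closed unit disc $\overline{\D}$.

\begin{theorem} \label{the:general}
  For all $n$, $\delta$ and $k \geq 1$ there is a constant $C$ such that
  the following holds. If the complement $K$ of $\Omega$ is non-empty
  and contained in $\overline{\D}$, then all data \eqref{eq:data} have a
  solution with
  \[
  |g(z)| \leq C L_k \Bigl( \frac{1}{\dist(z,K)} \Bigr), \qquad
  z \in \Omega .
  \]
\end{theorem}

\begin{remark}
  These theorems fall short of a solution of the corona problem for
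  plane domains. Each additional logarithm requires polynomials of
  higher degree, and the constants grow with the degree, so we cannot
  let $k \to \infty$. What the theorems do show is that a counterexample
  can fail only very slowly. For fixed $n$ and $\delta$, forcing all
  solutions to have norm at least $M$ requires a connectivity which, as
  $M \to \infty$, exceeds every tower of exponentials in $M$ of fixed
  height.
\end{remark}

\section{Further definitions}

\subsection{Hat functions and seminorms}

Let $\Lambda(s) = \max(0, 1 - |s|)$ and
\[
\chi_x(z) = \Lambda \bigl( \operatorname{Re}(z-x)/r_x \bigr)
\Lambda \bigl( \operatorname{Im}(z-x)/r_x \bigr).
\]
The support of $\chi_x$ is $B_x$, and $|\db \chi_x| \leq 1/r_x$.
Bilinear interpolation gives
\begin{equation} \label{eq:hat}
  \sum_{x \in \X_t} \chi_x = 1, \qquad
  \chi_y = \sum_{x \in \X_t} \chi_y(x) \chi_x \quad (t \geq t_y).
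\end{equation}
If $t_x \geq t_y$ and $\chi_y(x) > 0$, then $B_x \subset B_y$.

For $u \in C_c^\infty(\C)$ and $i \geq 1$, put
$\ell_x(u) = \int \chi_x \db u = - \int u\, \db \chi_x$ and
\begin{align*}
  \|u\|_{y,i} &= \frac{1}{r_y} \int_{B_y} |u| + \sum_{s=0}^\infty 4^{-s}
  \sum_{x \in \X_{t_y+i+s}} \chi_y(x) |\ell_x(u)|, \\
  \rho_x(u) &= \min_{\alpha, \alpha' \in \C} \frac{1}{r_x} \int_{B_x}
  |u(z) - \alpha - \alpha' z| .
\end{align*}
We write $\mathscr{C} b = b * \frac{1}{\pi z}$ for the Cauchy transform,
so that $\db \mathscr{C} b = b$.

\subsection{Hankel forms} \label{sec:hankel}

Fix $F$, $\varphi$ and a degree $N$. On $\Pol_N$ we consider the forms
\[
H_x(a,b) = \ell_x \bigl( a(F) b(F) \varphi \bigr), \qquad
G_x(a) = \frac{1}{r_x} \int_{B_x} |a(F)|^2 |\varphi| .
\]
The first is bilinear, and we identify it with its matrix in the
monomial basis, which is a Hankel matrix. The second is Hermitian, with
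least eigenvalue $e_N(x)$. Let $|H| = (H^* H)^{1/2}$ and
\[
\Gamma_x(a) = \langle |H_x| a, a \rangle, \qquad A_x = G_x + \Gamma_x .
\]
Since $H_x$ is symmetric, Takagi's factorisation gives a matrix $S$ with
\begin{equation} \label{eq:takagi}
  H_x(a,b) = (Sa) \cdot (Sb), \qquad \Gamma_x(a) = \|Sa\|^2 .
\end{equation}
Moving $\db$ onto $\chi_x$, we see that
\begin{equation} \label{eq:HG}
  |H_x(a,b)| \leq \frac{1}{r_x} \int_{B_x} |a(F) b(F) \varphi|
  \leq G_x(a)^{1/2} G_x(b)^{1/2}.
\end{equation}
Since $\Gamma_x(b) \leq \|H_x b\| \|b\|$, the first inequality in
\eqref{eq:HG} implies
\begin{equation} \label{eq:square}
  A_x(a^2 q) \leq C_N \|q\|^2 G_x(a), \qquad
  \text{if } \|a\| = 1 \text{ and } a^2 q \in \Pol_N,\ q \neq 0.
\end{equation}

By \eqref{eq:hat} we have $H_y = \sum_{x \in \X_{t_y+s}} \chi_y(x) H_x$.
Hence the numbers
\[
D_{y,s} = \sum_{x \in \X_{t_y+s}} \chi_y(x) \tr |H_x| - \tr |H_y|,
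\qquad D_y = \sum_{s=0}^\infty 4^{-s} D_{y,s+1}
\]
are non-negative. We call $y$ \emph{regular} if $A_y(a) > D_y \|a\|^2$
for all non-zero $a \in \Pol_N$.

\section{Proof of Theorem~\ref{the:errors}} \label{sec:errors}

We begin with three lemmas on the Cauchy transform.

\begin{lemma} \label{lem:test}
  Let $i \geq 1$ and $r = 16^{-i} r_y$. Suppose that $\theta$ vanishes
  outside $\frac{7}{10} B_y$, that $|\theta| \leq 1$, and that
  $|\theta(z) - \theta(z')| \leq (|z-z'|/r)^{1/2}$. Then
  $|\int \theta\, \db u| \leq C \|u\|_{y,i}$ with an absolute constant.
\end{lemma}

\begin{proof}
  Let $\theta_s = \sum_{x \in \X_{t_y+i+s}} \theta(x) \chi_x$ for
  $s \geq 0$, and $\theta_{-1} = 0$. Then $\theta_s \to \theta$
  uniformly, and by \eqref{eq:hat}
  \[
  \theta_s - \theta_{s-1} = \sum_{x \in \X_{t_y+i+s}}
  \bigl( \theta(x) - \theta_{s-1}(x) \bigr) \chi_x .
  \]
  The coefficients are $O(4^{-s})$. They vanish outside $\frac45 B_y$,
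  and on that square $\chi_y \geq 1/25$. Integrate against $\db u$ and
  sum over $s$.
\end{proof}

\begin{lemma} \label{lem:poincare}
  The following statements hold.
  \begin{enumerate}
  \item[(a)] With an absolute constant $C$,
    \[
    \sum_{x : x^{(i)} = y} \rho_x(u) \leq C \|u\|_{y,i}, \qquad
    \sum_{x \in \X_t} \rho_x(u) \leq C \int |\db u| .
    \]
  \item[(b)] For every $\tau > 0$ there is an $M(\tau)$ such that, if $y$
    is the parent of $x$, then the functions $u$ with
    $\|u\|_{y,1} \leq 6$ can be divided into $M(\tau)$ classes, with
    $r_x^{-1} \int_{B_x} |u - u'| \leq \tau$ for $u, u'$ in the same
    class.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Take a smooth $\eta$ with $0 \leq \eta \leq 1$ and
  $|\nabla \eta| \leq C/r_y$, equal to $1$ on $\frac35 B_y$ and
  supported in $\frac{7}{10} B_y$. If $b$ is bounded and supported in
  $\frac35 B_y$, then
  \begin{equation} \label{eq:parts}
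    \int b u = - \int (\eta\, \mathscr{C} b)\, \db u -
    \int (\mathscr{C} b\, \db \eta)\, u .
  \end{equation}

  (a) Let $r = 16^{-i} r_y$. For each $x$ in the first sum, duality gives
  a function $b_x$ supported in $B_x$, with
  \[
  |b_x| \leq 1/r, \qquad \int b_x = \int z\, b_x = 0, \qquad
  \int b_x u = \rho_x(u).
  \]
  The two vanishing moments and the usual modulus of continuity of the
  Cauchy transform of a bounded function give, for $|z - z'| \leq r$,
  \[
  |\mathscr{C} b_x(z)| +
  \frac{|\mathscr{C} b_x(z) - \mathscr{C} b_x(z')|}{(|z-z'|/r)^{3/4}}
  \leq C \Bigl( 1 + \frac{|z-x|}{r} \Bigr)^{-3}.
  \]
  The right hand side has a bounded sum over $x$. Hence, with
  $b = \sum b_x$, the function $\mathscr{C} b$ is bounded by $C$, and
  $\eta\, \mathscr{C} b / C$ satisfies the assumptions of
  Lemma~\ref{lem:test}. The first inequality follows from
  \eqref{eq:nested} and \eqref{eq:parts}. For the second, make the same
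  construction for the finitely many $x \in \X_t$ with $\rho_x(u) > 0$,
  and use $\int bu = - \int \mathscr{C} b\, \db u$.

  (b) By translation and dilation we may assume that $y = 0$ and
  $r_x = 1$, which leaves $256$ possibilities for $x$. The Cauchy
  transform maps $L^\infty(B_x)$ boundedly into $C^{3/4}(B_y)$, and
  therefore compactly into $C^{1/2}(B_y)$. By \eqref{eq:parts} and
  Lemma~\ref{lem:test}, for every $\tau' > 0$ there are finitely many
  $b_1, \ldots, b_P$ in the unit ball of $L^\infty(B_x)$ such that
  \[
  \int_{B_x} |u| \leq \max_l \Bigl| \int b_l u \Bigr| + \tau' \|u\|_{y,1}
  \]
  for all $u$. Take $\tau' = \tau/24$, and classify the functions $u$ by
  the approximate values of the bounded numbers $\int b_l u$.
\end{proof}

\begin{lemma} \label{lem:affine}
  If $P \in \Pol_l$ and $\|P\| = 1$, then
  $e_{l+2}(x) \leq C_l \sum_{p=0}^2 \rho_x(P(F) F^p \varphi)$.
\end{lemma}

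\begin{proof}
  The three best affine approximations to $P(F) F^p \varphi$ on $B_x$
  are linearly dependent. Hence there is a $q \in \Pol_2$ with
  $\|q\| = 1$ such that $r_x^{-1} \int_{B_x} |P(F) q(F) \varphi|$ is at
  most $\sum_p \rho_x(P(F) F^p \varphi)$. Since $\|Pq\|$ is comparable
  to $1$ and $Pq$ is bounded on the unit disc, the lemma follows.
\end{proof}

We turn to the trace norm.

\begin{lemma} \label{lem:trace}
  For $a \in \Pol_N$ and $s \geq 1$,
  \begin{equation} \label{eq:conserve}
    \sum_{x \in \X_{t_y+s}} \chi_y(x) \Gamma_x(a) \leq
    2 \Gamma_y(a) + 2 D_{y,s} \|a\|^2 .
  \end{equation}
  If $0 \leq \lambda_y \leq \lambda$ on $B_y$ for all $y$, then
  \begin{equation} \label{eq:total}
    \sum_y \lambda_y D_{y,s} \leq C_N\, s \int \lambda\, |\db \varphi| .
  \end{equation}
\end{lemma}

\begin{proof}
  Multiply all matrices on the left by one unitary matrix, so that $H_y$
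  becomes $|H_y|$. The terms $\chi_y(x) H_x$ then have polar
  decompositions $U_x R_x$, with $U_x$ unitary,
  $R_x = \chi_y(x) |H_x|$ and $\sum U_x R_x = |H_y|$. In the
  Hilbert--Schmidt norm,
  \[
  \sum_x \| R_x^{1/2} (I - U_x^*) \|^2 =
  2 \sum_x (\tr R_x - \operatorname{Re} \tr U_x R_x) = 2 D_{y,s}.
  \]
  If $Z$ denotes the left hand side of \eqref{eq:conserve}, then
  \begin{align*}
    Z - \Gamma_y(a) &= \sum_x \langle R_x^{1/2} a,
    R_x^{1/2} (I - U_x^*) a \rangle \\
    &\leq (2 Z D_{y,s})^{1/2} \|a\| \leq \tfrac12 Z + D_{y,s} \|a\|^2 .
  \end{align*}
  This proves \eqref{eq:conserve}.

  For a Borel set $U$, let $\tau_t$ be the sum of $\tr |H_y|$ over those
  $y \in \X_t$ with $B_y \subset U$. Since
  $\tr |H_y| \leq C_N \int \chi_y |\db \varphi|$, we have
  $0 \leq \tau_t \leq C_N \int_U |\db \varphi|$. The sum of $D_{y,s}$
  over the same nodes is at most $\tau_{t+s} - \tau_t$, by
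  \eqref{eq:hat}. Summing over $t$ gives
  \[
  \sum_{B_y \subset U} D_{y,s} \leq C_N\, s \int_U |\db \varphi| .
  \]
  Take $U = \{ \lambda > v \}$ and integrate over $v > 0$ to get
  \eqref{eq:total}.
\end{proof}

By \eqref{eq:takagi} we have $2|H_x(a,b)| \leq \Gamma_x(a) + \Gamma_x(b)$.
So \eqref{eq:conserve} and \eqref{eq:HG} imply, for $a, b \in \Pol_N$,
\begin{equation} \label{eq:product}
  \| a(F) b(F) \varphi \|_{y,i} \leq \tfrac43 \bigl( A_y(a) + A_y(b)
  \bigr) + \bigl( \|a\|^2 + \|b\|^2 \bigr) \sum_{s=0}^\infty 4^{-s}
  D_{y,i+s}.
\end{equation}

In the next lemma it is essential that the constants do not depend on
$N$.

\begin{lemma} \label{lem:decay}
  For every $\varepsilon > 0$ there is an integer $m_0$, independent of
  $N$, with the following property. If the parent $y$ of $x$ is regular,
  then $A_x \leq 32 A_y$ on $\Pol_N$, and $A_x \leq 2 \varepsilon A_y$ on
  a subspace of dimension at least $\frac12 (N+1) - m_0$.
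\end{lemma}

\begin{proof}
  We have $G_x \leq 16 G_y$. Since $\chi_y(x) \geq 1/4$,
  \eqref{eq:conserve} and regularity give $\Gamma_x \leq 16 A_y$. This is
  the first statement.

  We next bound the number of eigenvalues of $G_x$, relative to the inner
  product $A_y$, that exceed $\varepsilon$. Let $a_1, \ldots, a_P$ be
  corresponding eigenvectors, orthonormal for $A_y$, and put
  $h_l = a_l(F)$. Let $\sigma$ be the measure with density
  $|\varphi|/r_x$ on $B_x$. The $h_l$ are orthogonal in $L^2(\sigma)$,
  so
  \begin{equation} \label{eq:apart}
    \int |h_l - h_{l'}|^2 \, d\sigma > 2 \varepsilon, \qquad l \neq l'.
  \end{equation}
  By \eqref{eq:product} and regularity,
  $\| h_l h_{l'} \varphi \|_{y,1} \leq 6$ for all $l, l'$. Let
  $\tau = \varepsilon/4$ and $m_0 = M(\tau)^2$, with $M$ as in
  Lemma~\ref{lem:poincare}.

  Suppose that $P > m_0$. Then there are more than $M(\tau)$ indices for
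  which the functions $h_l^2 \varphi$ lie in one class. Fix one such
  index $p$. Among these indices there are $l \neq l'$ for which
  $h_l h_p \varphi$ and $h_{l'} h_p \varphi$ lie in one class. Pointwise,
  \[
  |h_l - h_{l'}|^2 \leq 2 |(h_l - h_{l'}) h_p| + |h_l - h_{l'}|
  \bigl( |h_l^2 - h_p^2|^{1/2} + |h_{l'}^2 - h_p^2|^{1/2} \bigr).
  \]
  The integral $Z$ in \eqref{eq:apart} therefore satisfies
  $Z \leq 2 \tau + 2 (Z \tau)^{1/2}$. Hence
  $Z \leq 8 \tau = 2 \varepsilon$, which is a contradiction.

  Thus $G_x \leq \varepsilon A_y$ on a subspace $\mathscr{K}$ of
  codimension at most $m_0$. Diagonalise $\Gamma_x$ relative to $A_y$ on
  $\mathscr{K}$, and let $\mathscr{L}$ be the span of the eigenvectors
  with eigenvalue greater than $\varepsilon$. It suffices to show that
  $\dim \mathscr{L} \leq \frac12 (N+1)$.

  The matrix $S$ in \eqref{eq:takagi} is injective on $\mathscr{L}$. If
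  the dimension were larger, then $S \mathscr{L}$ and its complex
  conjugate would have a non-zero vector in common. There would be
  non-zero $a, b \in \mathscr{L}$ with $Sb = \overline{Sa}$, and then
  \[
  H_x(a,b) = \Gamma_x(a)^{1/2} \Gamma_x(b)^{1/2} >
  \varepsilon A_y(a)^{1/2} A_y(b)^{1/2} \geq G_x(a)^{1/2} G_x(b)^{1/2}.
  \]
  This contradicts \eqref{eq:HG}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:errors}]
  Define $\varepsilon$ by $32 (2 \varepsilon)^{1/4} = 1/512$, take $m_0$
  from Lemma~\ref{lem:decay}, and put
  \[
  N + 1 = 4 m_0 + 8 j, \qquad \kappa = N + 1 - 2j, \qquad j' = 4N + 2 .
  \]
  Let $\Delta_x$ be the geometric mean of the $\kappa$ smallest
  eigenvalues of $A_x$. Then $\Delta_x^\kappa$ is the least determinant
  of a restriction of $A_x$ to a subspace of dimension $\kappa$. If $a$
  attains the minimum in $e_j(x)$, then $a^2 \Pol_{N-2j}$ has dimension
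  $\kappa$, so \eqref{eq:square} gives
  \begin{equation} \label{eq:sandwich}
    e_{j'}(x) \leq e_N(x) \leq \Delta_x \leq C e_j(x).
  \end{equation}

  Suppose that the parent $y$ of $x$ is regular, and consider a subspace
  on which $\Delta_y^\kappa$ is attained. It meets the subspace from
  Lemma~\ref{lem:decay} in dimension at least
  $\frac12 (N+1) - m_0 - 2j \geq \kappa/4$. Hence at least a quarter of
  the eigenvalues of $A_x$ relative to $A_y$ on it are at most
  $2 \varepsilon$, and the others are at most $32$. It follows that
  \begin{equation} \label{eq:contract}
    \Delta_x \leq \Delta_y / 512 .
  \end{equation}

  Put $\beta_i(x) = 0$ if $x^{(i)}$ is regular, and
  $\beta_i(x) = e_{j'}(x)$ otherwise. If $x^{(1)}, \ldots, x^{(T)}$ are
  all regular, then \eqref{eq:recursion} follows from
  \eqref{eq:sandwich} and \eqref{eq:contract}. Otherwise it is trivial.

  It remains to prove \eqref{eq:beta}. Let $y$ be a node that is not
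  regular. There is an $a \in \Pol_N$ with $\|a\| = 1$ and
  $G_y(a) \leq D_y$. We mark with a tilde the objects of
  Section~\ref{sec:hankel} formed with the degree $2N+2$. By
  \eqref{eq:square}, $\tilde A_y(a^2 w^p) \leq C D_y$ for $p = 0,1,2$.
  Apply \eqref{eq:product}, in degree $2N+2$, to $a^2$ and $a^2 w^p$.
  Together with Lemmas~\ref{lem:affine} and \ref{lem:poincare}, this
  gives
  \[
  \sum_{x : x^{(i)} = y} e_{j'}(x) \leq
  C \sum_{p=0}^2 \| a(F)^4 F^p \varphi \|_{y,i} \leq
  C D_y + C \sum_{s=0}^\infty 4^{-s} \tilde D_{y,i+s},
  \]
  where $C$ does not depend on $i$. Multiply by $\lambda_y$, sum over
  $y$, and use \eqref{eq:total}.
\end{proof}

\section{Proof of Lemma~\ref{lem:main}} \label{sec:lemma}

We may assume that $n \geq 2$ and that the right hand side in the lemma
is finite. Constants in this section depend only on $n$, $\delta$ and
$j$. Polynomials now have $n$ variables $w = (w_1, \ldots, w_n)$.
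Monomials are orthonormal, and matrices carry the Hilbert--Schmidt norm.

\subsection{The polynomials $Q_x$}

Fix a node $x$ and an index $l$. For $p < q$, take a polynomial that
attains the minimum in $e_j(x; f_l, V_{pq})$, and let $P_l$ be the
product of the squares of these polynomials. Then $\|P_l\|$ is
comparable to $1$, and
\[
\frac{1}{r_x} \int_{B_x} |P_l(f_l)| |V| \leq
C \sum_{p,q} e_j(x; f_l, V_{pq}).
\]
Let $\delta' = \delta/(2 \sqrt n)$, and let $Q_l(\zeta)$ be the product
of $1 - \zeta/\alpha$ over those roots $\alpha$ of $P_l$ with
$|\alpha| \geq \delta'$. The coefficients of $Q_l$ are bounded. The
leading coefficient of $P_l$, multiplied by the product of these roots,
has modulus at least $\|P_l\|/C$. Hence
$|Q_l(\zeta)| \leq C |P_l(\zeta)|$ when $|\zeta| \geq 2 \delta'$.

At each point of $\Omega$, some $|f_l|$ is at least $2 \delta'$. The
polynomial $Q_x(w) = \prod_l Q_l(w_l)$ therefore satisfies
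\begin{equation} \label{eq:eps}
  \epsilon_x := \frac{1}{r_x} \int_{B_x} |Q_x(f)| |V| \leq
  C \sum_{l,p,q} e_j(x; f_l, V_{pq}).
\end{equation}
Moreover $Q_x(0) = 1$, $\deg Q_x \leq N$ and $\|Q_x\| \leq C_0$, where
$N$ and $C_0$ are constants.

The polynomials $Q_x$ may vary erratically with $x$. We shall combine
them with other polynomials, which depend smoothly on a martingale.

\subsection{Smooth elimination}

Let $E$ be the space of polynomials of degree at most $N$. Write
$E = \C \one \oplus E_0$, where $E_0$ consists of those that vanish at
$0$, and put $\nu = \dim E_0$. Let $E'$ be the space of $n \times n$
matrices of polynomials of degree at most $(\nu+2)N$. Define a linear
map $M_x$ from $E$ to the dual of $E'$ by
\[
\langle M_x P, R \rangle = \int \chi_x P(f) \sum_{p,q} R_{pq}(f)\,
\db V_{pq} .
\]
Integration by parts gives $\|M_x Q_x\| \leq C \epsilon_x$.

Define $c$ by $(C_0 + \sqrt\nu) \sqrt c = 1/2$. Take a smooth function
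$\phi \colon \mathbb{R} \to [0,1]$ that equals $1$ on $(-\infty, c/2]$
and $0$ on $[c,\infty)$, and let $\phi_1(s) = (1 - \phi(s))/s$. For a
linear map $M \neq 0$ from $E$ to the dual of $E'$, with restriction
$M_0$ to $E_0$, put
\[
\Theta(M) = I - \phi_1 \Bigl( \frac{M_0^* M_0}{\|M\|^2} \Bigr)
\frac{M_0^* M}{\|M\|^2},
\]
and put $\Theta(0) = I$. The map $\Theta$ is bounded, homogeneous of
degree $0$, and smooth away from $0$. The operator $\Theta(M)$ on $E$
preserves the value at $0$ of a polynomial, and
\begin{equation} \label{eq:left}
  M \Theta(M) = \phi \bigl( M_0 M_0^* / \|M\|^2 \bigr) M .
\end{equation}
Let $M_x^{(0)} = M_x$ and $Q_x^{(0)} = \one$. For $1 \leq i \leq \nu$,
define
\[
\Theta_x^{(i)} = \Theta(M_x^{(i-1)}), \qquad
M_x^{(i)} = M_x^{(i-1)} \Theta_x^{(i)}, \qquad
Q_x^{(i)} = \Theta_x^{(1)} \cdots \Theta_x^{(i)} \one .
\]
Then $Q_x^{(i)}(0) = 1$, $\|Q_x^{(i)}\| \leq C$ and
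$M_x Q_x^{(i)} = M_x^{(i)} \one$.

\begin{lemma} \label{lem:last}
  We have $\|M_x^{(\nu)}\| \leq C \epsilon_x$.
\end{lemma}

\begin{proof}
  By \eqref{eq:left}, each step is a left multiplication by a
  contraction. So $\|M_x^{(i)}\|$ and $\|M_x^{(i)} Q_x\|$ decrease with
  $i$. Suppose that for some $M = M_x^{(i)}$ the operator norm of $M_0$
  is at most $\sqrt c\, \|M\|$. Since $Q_x - \one \in E_0$,
  \[
  \|M\| \leq \|M \one\| + \|M_0\| \leq
  \|M Q_x\| + (C_0 + \sqrt\nu) \sqrt c\, \|M\| .
  \]
  Hence $\|M\| \leq 2 \|M_x Q_x\|$, and we are done. If this fails for
  all $i < \nu$, then \eqref{eq:left} shows that the rank of $M_0$ drops
  at every step. So $M_0 = 0$ for $i = \nu$, and the same argument
  applies.
\end{proof}

Fix integers $t_0 < t_1$. For a family of vectors $X_x$, finitely many
of them non-zero in each $\X_t$, put
\[
\bar X_x = \sum_{y \in \X_{t_x+1}} \chi_x(y) X_y, \qquad
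\|X\|_* = \sum_{x \in \X_{t_1}} \|X_x\| +
\sum_{t_0 \leq t_x < t_1} \| \bar X_x - X_x \| .
\]

\begin{lemma} \label{lem:convex}
  Let $\Phi$ be a map between finite-dimensional spaces which is smooth
  away from $0$ and positively homogeneous of degree $1$. Then
  $\|\Phi(X)\|_* \leq C_\Phi \|X\|_*$.
\end{lemma}

\begin{proof}
  We may assume that $\Phi$ is real-valued. Its Hessian at $X$
  annihilates $X$ and is $O(1/\|X\|)$. Hence $\Phi(X) + C \|X\|$ is
  convex and non-negative for large $C$. It therefore suffices to treat
  a convex, non-negative, homogeneous and Lipschitz $\Phi$. Then
  \[
  \sum_y \chi_x(y) \Phi(X_y) - \Phi(X_x) \geq
  \Phi(\bar X_x) - \Phi(X_x) \geq - C \|\bar X_x - X_x\| .
  \]
  By \eqref{eq:hat}, the sum of the left hand sides over
  $t_0 \leq t_x < t_1$ telescopes, and it is at most
  $\sum_{x \in \X_{t_1}} \Phi(X_x)$. So the sum of their absolute values
  is at most $C \|X\|_*$.
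\end{proof}

\begin{lemma} \label{lem:drift}
  Let $1 \leq i \leq \nu$, and let $\pi$ be a monomial in the entries of
  $\Theta^{(1)}, \ldots, \Theta^{(i)}$. Then
  $\| \pi M^{(i-1)} \|_* \leq C_\pi \int |\db V|$.
\end{lemma}

\begin{proof}
  Suppose that the bound holds when the monomial does not involve
  $\Theta^{(i)}$. This is true for $i = 1$, because $\bar M_x = M_x$.
  Write $\pi = \pi' \pi''(\Theta^{(i)})$, where $\pi'$ does not involve
  $\Theta^{(i)}$. The pair
  \[
  X = (X_1, X_2) = (M^{(i-1)}, \pi' M^{(i-1)})
  \]
  takes values in a cone $\|X_2\| \leq C \|X_1\|$. On this cone, the map
  $X \mapsto \pi''(\Theta(X_1)) X_2$ agrees with a map as in
  Lemma~\ref{lem:convex}, obtained by multiplying it with a cut-off
  function of $\|X_1\|/\|X\|$. This proves the bound for $\pi$. Since
  $M^{(i)} = M^{(i-1)} \Theta^{(i)}$, it also proves the initial
  supposition for $i+1$.
\end{proof}

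\subsection{A telescoping sum}

Put $Q_x^{(\nu+1)} = Q_x$ and
$\Pi_x^{(i)} = Q_x^{(1)} \cdots Q_x^{(i)}$, with $\Pi_x^{(i)} = 1$ for
$i \leq 0$. Fix a linear map $\gamma \colon E \to E^n$ with
$w \cdot \gamma(P) = P(0) - P$, and let $h_x^{(i)} = \gamma(Q_x^{(i)})$.
Define functions of $w$ by
\[
g_x^{(\nu+1)} = \xi, \qquad
g_x^{(i-1)} = h_x^{(i)} + Q_x^{(i)} g_x^{(i)}, \qquad g_x = g_x^{(0)}.
\]
They satisfy $w \cdot g_x^{(i)} = 1$ and are bounded by $C$ on
$\delta \leq |w| \leq 1$. For $i \leq \nu$,
\begin{equation} \label{eq:split}
  g_x^{(i)} = p_x^{(i)} + Q_x^{(i+1)} \cdots Q_x^{(\nu+1)} \xi,
\end{equation}
where $p_x^{(i)}$ is a vector of polynomials with bounded coefficients.
From now on, all functions of $w$ are evaluated at $w = f(z)$. We write
\begin{equation} \label{eq:Vab}
  V(a,b) = \sum_{p,q} a_p b_q V_{pq} =
  (a \cdot f)(b \cdot \psi) - (b \cdot f)(a \cdot \psi).
\end{equation}

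Consider the sums
\[
S_t = \sum_{x \in \X_t} \int (g_x \cdot \psi)\, \db \chi_x .
\]
Clearly $S_t \to 0$ as $t \to -\infty$. Integration by parts and
\eqref{eq:split} give
\[
S_t = - \sum_{x \in \X_t} \int \chi_x\, g_x \cdot \db \psi -
\sum_{x \in \X_t} \int \chi_x \Pi_x^{(\nu+1)}\, \db (\xi(f)) \cdot \psi .
\]
Since $f \cdot \xi(f) = 1$, we have
$\db(\xi(f)) \cdot \psi = V(\xi, \db (\xi(f)))$. The second sum is
therefore at most $C_{f,\psi} 16^{-t} \sum_x \epsilon_x$, which tends to
$0$ as $t \to \infty$. In the first sum,
$(g_x - \xi) \cdot \db \psi = (\db V)(\xi, g_x)$. Hence
\begin{equation} \label{eq:limit}
  \limsup_{t \to \infty} \Bigl| S_t + \int \xi(f) \cdot \db \psi \Bigr|
  \leq C \int |\db V| .
\end{equation}

By \eqref{eq:hat},
\begin{equation} \label{eq:increment}
  S_{t+1} - S_t = \sum_{x \in \X_t} \sum_{y \in \X_{t+1}} \chi_x(y)
  \int (g_y - g_x) \cdot \psi\, \db \chi_y .
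\end{equation}
From the recursive definition of $g^{(i)}$ and \eqref{eq:Vab} we get
\[
(g_y^{(i-1)} - g_x^{(i-1)}) \cdot \psi =
V(g_x^{(i)}, h_y^{(i)} - h_x^{(i)}) +
Q_y^{(i)} (g_y^{(i)} - g_x^{(i)}) \cdot \psi,
\]
and so
\[
(g_y - g_x) \cdot \psi = \sum_{i=1}^\nu \Pi_y^{(i-1)}
V(g_x^{(i)}, h_y^{(i)} - h_x^{(i)}) +
\Pi_y^{(\nu)} V(g_x^{(\nu)}, g_y^{(\nu)}).
\]
On the right, replace every $g^{(i)}$ by $p^{(i)}$. By
\eqref{eq:split}, this changes the expression by at most
$C (|Q_x| + |Q_y|) |V|$. The total change in \eqref{eq:increment},
summed over all $t$, is at most $C \sum_x \epsilon_x$.

What remains is polynomial in $f$, so we can move $\db$ from $\chi_y$
onto $V$. The last term becomes
\[
- \bigl\langle M_y^{(\nu)} \one,\
\Pi_y^{(\nu-1)} p_x^{(\nu)} \otimes p_y^{(\nu)} \bigr\rangle,
\]
which is $O(\epsilon_y)$ by Lemma~\ref{lem:last}. The $i$th term becomes
\begin{equation} \label{eq:ith}
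  - \bigl\langle M_y^{(i-1)} \one,\ \Pi_y^{(i-2)} p_x^{(i)} \otimes
  (h_y^{(i)} - h_x^{(i)}) \bigr\rangle .
\end{equation}
Let $X_y$ be the list of the products $\pi M_y^{(i-1)}$, where $\pi$
runs over the monomials of degree at most $\nu^2$ in the entries of
$\Theta_y^{(1)}, \ldots, \Theta_y^{(i)}$. Then \eqref{eq:ith} equals
$\mathscr{F}_x(X_y)$, where $\mathscr{F}_x$ is a linear functional of
norm at most $C$ that depends only on $x$. Moreover
$\mathscr{F}_x(X_x) = 0$, because the last factor in \eqref{eq:ith}
vanishes when $y$ is replaced by $x$. Hence
\[
\Bigl| \sum_y \chi_x(y) \mathscr{F}_x(X_y) \Bigr| =
| \mathscr{F}_x(\bar X_x - X_x) | \leq C \| \bar X_x - X_x \| .
\]
By Lemma~\ref{lem:drift}, the sum of these terms over
$t_0 \leq t_x < t_1$ is at most $C \int |\db V|$. We have shown that
\[
|S_{t_1} - S_{t_0}| \leq C \int |\db V| + C \sum_x \epsilon_x .
\]
Let $t_0 \to -\infty$ and $t_1 \to \infty$. Lemma~\ref{lem:main} now
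follows from \eqref{eq:limit} and \eqref{eq:eps}. \qed

\section{Proof of Theorem~\ref{the:finite}}

We need a crude estimate of $\sum_x e_1(x)$ to start from. Recall that a
function $W \geq 0$ on $\D$ is a \emph{Carleson density} with constant
$C$ if its integral over the part of $\D$ within distance $l$ of any
boundary point is at most $Cl$. We use two classical facts
\cite[Theorems~II.3.9 and VI.3.4]{garnett}. If $W$ is such a density and
$h$ is holomorphic near $\overline{\D}$, then
$\int |h| W \leq C' \int_{\partial \D} |h| \, ds$. If $U$ is harmonic
and $|U| \leq 1$, then $|\nabla U|^2 (1 - |z|)$ is a Carleson density
with an absolute constant.

\begin{lemma} \label{lem:carleson}
  Let $W$ be a Carleson density with constant $1$ such that
  $W \leq 1/(1-|z|)$. Then $\int W |\varphi| \leq C \int |\db \varphi|$
  for $\varphi \in C_c^\infty(\D)$.
\end{lemma}

\begin{proof}
  Let
  \[
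  \mathsf{k}(z,\zeta) = \frac{1}{z - \zeta} +
  \frac{\bar\zeta}{1 - \bar\zeta z} =
  \frac{1 - |\zeta|^2}{(z - \zeta)(1 - \bar\zeta z)}, \qquad
  \varphi_0(z) = \frac1\pi \int \mathsf{k}(z,\cdot)\, \db \varphi .
  \]
  We have $\int |\mathsf{k}(\cdot,\zeta)| W \leq C$. Indeed, on the disc
  $|z - \zeta| \leq (1 - |\zeta|)/2$ we use the pointwise bound on $W$.
  Outside it,
  $|\mathsf{k}| \leq 5 (1 - |\zeta|^2) |1 - \bar\zeta z|^{-2}$, and the
  first fact above applies. Hence
  $\int W |\varphi_0| \leq C \int |\db \varphi|$.

  The function $\varphi_0 - \varphi$ is holomorphic near
  $\overline{\D}$. On the unit circle it equals $\varphi_0$, and there
  $|\mathsf{k}|$ is the Poisson kernel. So the first fact gives
  $\int W |\varphi_0 - \varphi| \leq C \int |\db \varphi|$.
\end{proof}

\begin{lemma} \label{lem:disc}
  Let $F$ be the Cauchy integral, outside a closed disc, of a function
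  of modulus at most $1$ on its boundary. There are constants $c_x$ such
  that, for all $\varphi \in C_c^\infty(\C)$ supported outside the disc,
  \[
  \sum_x \frac{1}{r_x} \int_{B_x} \min (1, |F - c_x|^2)\, |\varphi|
  \leq C \int |\db \varphi| .
  \]
\end{lemma}

\begin{proof}
  Translate and dilate the plane, together with the grid, so that the
  disc is $\overline{\D}$. Both sides are multiplied by the same factor.
  Put $d(z) = |z| - 1$. We have $|F'| \leq C/d$, and for $|z| \geq 3/2$
  we have $|F| \leq C/|z|$ and $|F'| \leq C/|z|^2$. Moreover
  $F' = \partial U$, where $U$ is the bounded harmonic extension of the
  boundary function. Hence $|F'|^2 d$ is a Carleson density on the outer
  side of the circle.

  Write the sum in the lemma as $\int W |\varphi|$. We choose $c_x$, and
  estimate the contribution to $W$, for three kinds of squares that meet
  $\{ |z| > 1 \}$.
  \begin{enumerate}
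  \item If $\dist(B_x, \D) \geq 4 r_x$, put $c_x = F(x)$. These squares
    contribute at most
    $C d(z) \sup \{\, |F'(z')|^2 : |z' - z| \leq d(z)/2 \,\}$. This is
    $O(1/d)$, it is $O(|z|^{-3})$ for $|z| \geq 2$, and it is a Carleson
    density by the mean value inequality.
  \item For the other squares with $r_x \geq 1/100$, put $c_x = 0$. They
    contribute at most $C |z|^{-2}$.
  \item The remaining squares lie in $\{ d < 7 r_x \}$, so together they
    contribute at most $C/d$, and only where $d < 1/10$. Put
    $c_x = F((1 + 7 r_x) x/|x|)$. Use Hardy's inequality
    \[
    \int_0^R |v|^2 \, ds \leq C R |v(R)|^2 +
    C \int_0^R |v'|^2 s^2 \, ds
    \]
    along radii, with $R = 7 r_x$, and the mean value inequality for
    $F'$ near the end points. This gives
    \[
    \int_{B_x \setminus \D} |F - c_x|^2 \leq
    C \int_{20 B_x \setminus \D} |F'|^2 d^2 .
    \]
    Consider a disc of radius $l \leq 1$ centred on the circle. On it,
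    the squares with $r_x > l$ contribute at most $C/l$ to $W$. Those
    with $r_x \leq l$ contribute to the integral of $W$ at most $C$
    times the integral of $|F'|^2 d$ over a concentric disc of radius
    $Cl$. So we again get a Carleson density.
  \end{enumerate}
  It follows that $|\zeta|^{-2} W(1/\zeta)/C$ satisfies the assumptions
  of Lemma~\ref{lem:carleson}. Apply that lemma to
  $\zeta^{-2} \varphi(1/\zeta)$. This substitution changes neither
  $\int W |\varphi|$ nor $\int |\db \varphi|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:finite}]
  Isolated boundary points are removable. By Koebe's theorem for
  finitely connected domains, we may therefore assume that $\Omega$ is
  the complement in the sphere of at most $m$ disjoint closed discs in
  $\C$. Let $F$ be holomorphic on $\Omega$ with $|F| \leq 1$, and let
  $\varphi \in C_c^\infty(\Omega \cap \C)$.

  Enlarge the discs slightly, keeping them disjoint from each other and
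  from the support of $\varphi$. Cauchy's formula gives
  $F = F(\infty) + \sum_l F_l$, with at most $m$ functions $F_l$ as in
  Lemma~\ref{lem:disc}. Let $c_{l,x}$ be their constants, and let $c_x$
  be the point of $\overline{\D}$ nearest to
  $F(\infty) + \sum_l c_{l,x}$. Then
  \[
  |F - c_x|^2 \leq 4 m \sum_l \min (1, |F_l - c_{l,x}|^2).
  \]
  Since $\|w - c_x\| \geq 1$, we obtain
  $\sum_x e_1(x) \leq C m^2 \int |\db \varphi|$.

  Suppose now that $\sum_x e_j(x) \leq R \int |\db \varphi|$ with
  $R \geq 2$. Every node is the $T$th ancestor of $256^T$ nodes. Summing
  \eqref{eq:recursion} and using \eqref{eq:beta} with $\lambda = 1$, we
  get
  \[
  \sum_x e_{j'}(x) \leq C (2^{-T} R + T^2) \int |\db \varphi| .
  \]
  With $T = \lceil \log_2 R \rceil$, the factor is at most
  $C (\log R)^2$. After $k+1$ such steps we reach a degree $j$, which
  depends only on $k$, for which
  \[
  \sum_x e_j(x) \leq C L_{k+1}(m)^2 \int |\db \varphi| \leq
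  C' L_k(m) \int |\db \varphi| .
  \]
  We apply this with $F = f_l$ and $\varphi = V_{pq}$.
  Lemmas~\ref{lem:main} and \ref{lem:duality} give a solution on
  $\Omega \cap \C$ bounded by $C L_k(m)$, and it extends to $\infty$.
\end{proof}

\section{Proof of Theorem~\ref{the:general}}

We proceed as in the previous section, but let $T$ depend on the scale.
Let $F$ be holomorphic on $\Omega$ with $|F| \leq 1$, let
$\varphi \in C_c^\infty(\Omega \cap \C)$, and put $d(z) = \dist(z,K)$. By
Lemmas~\ref{lem:main} and \ref{lem:duality}, it suffices to find a degree
$j$, depending only on $k$, such that
\begin{equation} \label{eq:goal}
  \sum_x e_j(x) \leq C \int L_k(1/d)\, |\db \varphi| .
\end{equation}
The resulting solution is bounded near $\infty$ and extends to that
point.

Call $x$ \emph{active} if $2 B_x$ meets $K$. The parent of an active
node is active, and every node has an active ancestor. We denote sums
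over active nodes by $\sum'$. Put $t^+ = \max(t,0)$ and
$\omega_k(t) = L_k(1 + t^+)^3$.

\begin{lemma} \label{lem:active}
  For every $k \geq 0$ there are $j$ and $C$, depending only on $k$,
  such that
  \begin{equation} \label{eq:weighted}
    \sideset{}{'}\sum_x \frac{e_j(x)}{\omega_k(t_x)} \leq
    C \int |\db \varphi|, \qquad
    \sideset{}{'}\sum_x e_{j'}(x) \leq
    C \int L_{k+1}(1/d)^3 |\db \varphi| .
  \end{equation}
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:affine} with $P = 1$ and Lemma~\ref{lem:poincare},
  \[
  \sum_{x \in \X_t} e_2(x) \leq C \int |\db \varphi|
  \]
  for every $t$. For $t < 0$ we can do better. Schwarz's lemma gives
  $|F - F(\infty)| \leq 2 \min(1, 1/|z|)$, and
  $\varphi = \mathscr{C} \db \varphi$, so
  \[
  \sum_{x \in \X_t} e_1(x) \leq C\, 16^t \int \min(1, |z|^{-2})
  |\varphi| \leq C\, 16^t \int |\db \varphi| .
  \]
  Thus the first inequality in \eqref{eq:weighted} holds for $k = 0$,
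  with $j = 2$.

  Suppose that it holds for some $k$ and $j$. For each active $x$, use
  \eqref{eq:recursion} with $T = T(t_x)$, where
  $T(t) = 1 + \lceil \log_2 \omega_k(t) \rceil$. This function is
  non-decreasing, so the first terms in \eqref{eq:recursion} have sum at
  most
  \[
  C \sideset{}{'}\sum_y e_j(y) \sum_{T \geq T(t_y)} 2^{-T} \leq
  C \sideset{}{'}\sum_y \frac{e_j(y)}{\omega_k(t_y)} \leq
  C \int |\db \varphi| .
  \]
  The term $\beta_i(x)$ occurs only if $i \leq T(t_y + i)$, where
  $y = x^{(i)}$. Since $L_{k+1}$ is subadditive,
  \[
  T(t_y + i) \leq C L_{k+1}(1 + t_y^+) + C L_{k+1}(i),
  \]
  and $L_{k+1}(i) = o(i)$. So $i^3 \leq C \omega_{k+1}(t_y)$ whenever
  $\beta_i(x)$ occurs. For any non-increasing function $v$ with
  $0 \leq v \leq 1$, we conclude that
  \[
  \sideset{}{'}\sum_x v(t_x) e_{j'}(x) \leq C \int |\db \varphi| +
  C \sum_{i=1}^\infty i^{-3} \sideset{}{'}\sum_x
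  (v \omega_{k+1})(t_{x^{(i)}})\, \beta_i(x).
  \]

  With $v = 1/\omega_{k+1}$, we use \eqref{eq:beta} with $\lambda = 1$
  and get the first inequality in \eqref{eq:weighted} for $k+1$ and $j'$.
  With $v = 1$, we note that if $y$ is active, then $d \leq 5 r_y$ on
  $B_y$, and hence $\omega_{k+1}(t_y) \leq C L_{k+1}(1/d)^3$ on $B_y$.
  We use \eqref{eq:beta} with $\lambda_y = \omega_{k+1}(t_y)$ for active
  $y$ and $\lambda_y = 0$ otherwise. This gives the second inequality in
  \eqref{eq:weighted}.
\end{proof}

It remains to consider nodes that are not active. Each of them is a
descendant $x$, with $x^{(i)} = y$ and $i \geq 0$, of a node $y$ which
is not active but has an active parent. Since $2 B_y \subset \Omega$, we
have $|F - F(x)| \leq C\, 16^{-i}$ on $B_x$. Let $a$ attain the minimum
in $e_{j'}(y^{(1)})$. Testing with the polynomial $a(w)(w - F(x))$ gives
\[
\sum_{x : x^{(i)} = y} e_{j'+1}(x) \leq
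C\, 16^{-2i} \frac{16^i}{r_y} \int_{B_y} |a(F)|^2 |\varphi| \leq
C\, 16^{-i} e_{j'}(y^{(1)}).
\]
Summing over $i$ and $y$, we find that
$\sum_x e_{j'+1}(x) \leq C \sum'_x e_{j'}(x)$. Since
$L_{k+1}^3 \leq C L_k$ for $k \geq 1$, Lemma~\ref{lem:active} gives
\eqref{eq:goal} with the degree $j' + 1$. This completes the proof of
Theorem~\ref{the:general}. \qed

\begin{thebibliography}{99}

\bibitem{alling} N.~L. Alling, \emph{A proof of the corona conjecture
  for finite open Riemann surfaces}, Bull. Amer. Math. Soc. 70 (1964),
  110--112.

\bibitem{barrettdiller} D.~E. Barrett, J.~Diller, \emph{A new
  construction of Riemann surfaces with corona}, J. Geom. Anal. 8
  (1998), 341--347.

\bibitem{behrens} M.~Behrens, \emph{The corona conjecture for a class of
  infinitely connected domains}, Bull. Amer. Math. Soc. 76 (1970),
  387--391.

\bibitem{burkholder} D.~L. Burkholder, \emph{Boundary value problems and
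  sharp inequalities for martingale transforms}, Ann. Probab. 12 (1984),
  647--702.

\bibitem{carleson} L.~Carleson, \emph{Interpolations by bounded analytic
  functions and the corona problem}, Ann. of Math. 76 (1962), 547--559.

\bibitem{gamelin} T.~W. Gamelin, \emph{Localization of the corona
  problem}, Pacific J. Math. 34 (1970), 73--81.

\bibitem{gamelinbook} T.~W. Gamelin, \emph{Uniform algebras and Jensen
  measures}, Cambridge University Press, 1978.

\bibitem{garnett} J.~B. Garnett, \emph{Bounded analytic functions},
  revised first edition, Springer, 2007.

\bibitem{garnettjones} J.~B. Garnett, P.~W. Jones, \emph{The corona
  theorem for Denjoy domains}, Acta Math. 155 (1985), 27--40.

\bibitem{handy} J.~Handy, \emph{The corona theorem on the complements of
  certain square Cantor sets}, arXiv:0712.1039.

\bibitem{haranakai} M.~Hara, M.~Nakai, \emph{Corona theorem with bounds
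  for finitely sheeted disks}, T\^ohoku Math. J. 37 (1985), 225--240.

\bibitem{hormander} L.~H\"ormander, \emph{Generators for some rings of
  analytic functions}, Bull. Amer. Math. Soc. 73 (1967), 943--949.

\bibitem{jonesmarshall} P.~W. Jones, D.~E. Marshall, \emph{Critical
  points of Green's function, harmonic measure, and the corona problem},
  Ark. Mat. 23 (1985), 281--314.

\bibitem{moore} C.~N. Moore, \emph{The corona theorem for domains whose
  boundary lies in a smooth curve}, Proc. Amer. Math. Soc. 100 (1987),
  266--270.

\bibitem{newdelman} B.~M. NewDelman, \emph{Homogeneous subsets of a
  Lipschitz graph and the corona theorem}, arXiv:1002.3001.

\bibitem{stout} E.~L. Stout, \emph{Two theorems concerning functions
  holomorphic on multiply connected domains}, Bull. Amer. Math. Soc. 69
  (1963), 527--530.

\bibitem{vitushkin} A.~G. Vitushkin, \emph{The analytic capacity of sets
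  in problems of approximation theory}, Russian Math. Surveys 22 (1967),
  139--200.

\end{thebibliography}

\end{document}
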